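# Codes with small Schur product come from curves, and the exact asymptotic rank of multiplication in finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that three nearly MDS codes $A,B,C$ with $AB\perp C$ and nearly maximal total dimension are, outside a few coordinates, algebraic geometric codes on a single curve. The bound on the genus is sharp. There are three consequences.

1. For every sufficiently large square $q$, the tensor rank of multiplication in $\mathbb F_{q^k}$ over $\mathbb F_q$ is $\bigl(2+\frac{2}{\sqrt q-2}+o(1)\bigr)k$. So the Chudnovsky–Chudnovsky method is asymptotically optimal among all bilinear algorithms.
2. For large $q$, the Chen–Cramer secret sharing schemes have the smallest possible loss in corruption tolerance, up to a factor 4.
3. The Eisenbud–Harris conjecture on hyperplane sections holds in a linear range of its parameter.

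## 1. Introduction

Duursma and Park [DP] bound distances of codes, and adversary thresholds of secret sharing schemes, using coordinatewise products. Their basic tools, the AB bound [vLW] and the coset bound, apply to any linear codes with small products. They apply them to codes from curves. Algebraic decoding, multiplicative secret sharing and fast multiplication in finite fields rest on the same property. Can anything other than a curve supply this property, perhaps with better parameters? We show that near the optimum the answer is no.

### The inverse theorem

Let $F$ be an algebraically closed field and $\Omega$ a set of $n$ coordinates. A *code* is a subspace of $F^\Omega$. We write $k_U=\dim U$, and $UV$ for the span of all coordinatewise products $uv$. A code $U$ has *defect at most $e$* if its nonzero words have at most $k_U-1+e$ zeros.

A *trio* is a triple of codes $(A,B,C)$ such that $\sum_{P}a(P)b(P)c(P)=0$ for all $a\in A$, $b\in B$, $c\in C$. Its *genus* is
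$$\gamma=n+1-k_A-k_B-k_C .$$
Thus $\dim AB\le k_A+k_B-1+\gamma$. (The terms are adapted from [BDM, BCZ].) For an integer $e\ge1$, an *$e$-trio* is a trio with $|\gamma|\le e$ whose three codes have defect at most $e$. By Riemann–Roch and the residue theorem, a curve of genus $g$ yields trios of genus $g$ with defects at most $g$.

A *symmetry* of $(A,B)$ is a permutation of $\Omega$, combined with an automorphism of $F$, that preserves $A$ and $B$.

**Theorem 1.** *There is an absolute constant $\kappa$ with the following property. Let $(A,B,C)$ be an $e$-trio of genus $\gamma$ with $k_A,k_B,k_C\ge\kappa e$. Then there exist*

- *a smooth projective irreducible curve $X$ of genus $g\le\gamma$,*
- *a set $D\subseteq\Omega$, identified with a set of distinct points of $X$, with $|\Omega\setminus D|\le\kappa e$,*
- *an effective divisor $\Delta$ disjoint from $D$, with $\deg\Delta\le\kappa e$,*
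- *nonspecial line bundles $L,M,N$ with $L\otimes M\otimes N\cong\omega_X(D+\Delta)$,*

*such that the following hold.*

*(a) The codes $A,B,C$ embed in $H^0(L),H^0(M),H^0(N)$, each with codimension at most $\gamma-g$. Their coordinates in $D$ are given by evaluation.*

*(b) The linear system $A$ is base point free and maps $X$ birationally onto a curve in $\mathbb P(A^*)$. For at least $n-7(\gamma-g)$ coordinates $P$, the points $[\mathrm{ev}_P]\in\mathbb P(A^*)$ are distinct and each has exactly one preimage in $X$.*

*(c) Every symmetry of $(A,B)$ preserves the image of $X$ in $\mathbb P(A^*)$.*

For MDS codes with $\gamma=0$ this is the Vosper theorem of Mirandola and Zémor [MZ], a form of Castelnuovo's lemma. Márquez-Corbella and Pellikaan [MP] proved a related genus zero result for error-correcting pairs and asked for a converse of this kind in higher genus. Couvreur and Zémor [CZ] proved Freiman's $3k-4$ theorem for subspaces of a *field*. Here no field is given, and the main task is to construct one from finitely many coordinates.

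### Multiplication in finite fields

Let $N_q(g)$ be the maximal number of rational points on a curve of genus $g$ over $\mathbb F_q$. Ihara's constant is $\mathbf A_q=\limsup_g N_q(g)/g$. We have $\mathbf A_q=\sqrt q-1$ for square $q$ (Ihara, Tsfasman–Vlăduţ–Zink, Drinfeld–Vlăduţ; see [TVN]). Also $\mathbf A_q\to\infty$ as $q\to\infty$ [Se].

Let $\mu_q(k)$ be the tensor rank of multiplication in $\mathbb F_{q^k}$ over $\mathbb F_q$, and put $m_q=\liminf_k\mu_q(k)/k$. To our knowledge, the best general bounds were
$$2+\frac{2}{q-1}\ \le\ m_q\ \le\ 2+\frac{2}{\mathbf A_q-1},$$
for $q>2$ and for $\mathbf A_q>1$ respectively; see the survey [B+]. The lower bound is due to Shparlinski, Tsfasman and Vlăduţ [STV]. The upper bound comes from the method of [ChCh, STV] and was proved by Randriambololona [Ra, Theorem 6.3]. For square $q\ge 9$ it also bounds the limsup [Ra, Theorem 6.4]. We show that the upper bound is exact.

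**Theorem 2.** *There is an absolute constant $q_0$ such that, for all prime powers $q\ge q_0$,*
$$m_q=2+\frac{2}{\mathbf A_q-1}.$$
*If moreover $q$ is a square, then*
$$\lim_{k\to\infty}\frac{\mu_q(k)}k=2+\frac2{\sqrt q-2}.$$

### Secret sharing

A code $\mathcal C\subseteq\mathbb F_q^{\{0,\dots,n\}}$ defines a scheme whose secret is coordinate $0$. It is *$t$-private* if, for any set of at most $t$ other coordinates, some word vanishes on that set and equals $1$ at $0$. It is *$t$-strongly multiplicative* if in addition coordinate $0$ of a word of $\mathcal C\mathcal C$ is determined by any $n-t$ of the other coordinates.

The optimal corruption tolerance $\hat\tau(q)$ is the limsup of $3t/n$ over such schemes as $n\to\infty$ [CCCX]. Chen and Cramer [CC] obtained $1-\hat\tau(q)\le4/\mathbf A_q$. The known lower bound on $1-\hat\tau(q)$ has order $1/q$ [CCX].

**Theorem 3.** *For $q\ge q_0$ we have $\ 1/\mathbf A_q\le1-\hat\tau(q)\le4/\mathbf A_q$.*

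Whether curves can be avoided in constructing such schemes is a well-known question [CXY]. Our proof shows that they cannot when $t/n$ is close to $1/3$. Such a scheme is algebraic geometric, up to $O(n-3t)$ players and $O(n-3t)$ dimensions.

### Castelnuovo theory

**Theorem 4.** *In characteristic zero, let $\Gamma\subset\mathbb P^r$ be a general hyperplane section of a nondegenerate integral curve of degree $d$. Suppose that $\Gamma$ imposes $2r+1+\alpha$ conditions on quadrics, where $\alpha\ge0$ and*
$$\kappa(\alpha+1)\le\min(r+1,\ d-2r-1-\alpha).$$
*Then $\Gamma$ lies on an integral curve of degree at most $r+\alpha$.*

This conclusion is conjectured for $\alpha\le r-3$ and $d\ge2r+3+2\alpha$; see [EH], [Pk, Conjecture 2.10] and [Rt, Conjecture 1.2]. Without further hypotheses it was known only for $\alpha\le3$, by work of Castelnuovo, Fano, Eisenbud–Harris and Petrakiev.

The constants $\kappa$ and $q_0$ are effective but large, and we do not optimize them. Theorems 2 and 3 say nothing about small fields.

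### Method

A Plünnecke-type argument produces linear maps that behave like multiplication by a function with a simple pole at a coordinate $P$. These maps let us extend any multiplicative jet at $P$ by one order. Iterating gives a formal branch, and hence a curve (§3). Classical arguments then put almost all coordinates on the curve (§4). Finally, a rank count charges the exceptional coordinates to $\gamma-g$ (§5). This last step is what makes Theorem 2 exact.

## 2. Preliminaries

A quantity is *large* if it exceeds a sufficiently big absolute multiple of $e$. Constants in $O(e)$ are absolute and do not depend on that multiple.

For $S\subseteq\Omega$, let $U(-S)$ be the subcode of $U$ vanishing on $S$, and let $r_U(S)=\dim U|_S$. The set $S$ is *$U$-independent* if $r_U(S)=|S|$. An *information set* is a maximal independent set. A coordinate $P$ is *$U$-simple* if for each $Q\ne P$ some $u\in U$ has $u(P)=1$ and $u(Q)=0$.

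Suppose that $U$ has defect at most $e$. If $U(-S)\neq0$, it contains a nonzero word with at least $|S|+k_U-r_U(S)-1$ zeros. Hence
$$r_U(S)\ge\min(k_U,\ |S|-e).\tag{1}$$
If $k_U$ is large, it follows that at most $2e$ coordinates are not $U$-simple. A subcode of codimension $j$ has defect at most $e+j$.

Let $U,V$ be nonzero codes. Suppose that multiplication by each nonzero $v\in V$ has a kernel of dimension at most $f<k_U$ on $U$. Then
$$\dim UV\ge k_U+k_V-1-f.\tag{2}$$
Indeed, $V$ restricts injectively to the support of $U$. Choose there a $V$-independent set $S$ of size $k_V-1$, and choose $0\ne v\in V(-S)$. Then $UV$ has rank $|S|$ on $S$, while $vU$ vanishes on $S$.

In an $e$-trio with large dimensions, nonzero words from two different codes have a nonzero product. So (2) holds with $f=0$ for their subcodes, and in particular $\gamma\ge0$. By comparing valuations, (2) also holds with $f=0$ for finite-dimensional subspaces of $F((z))$ or of a function field over $F$.

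We use **Kneser's theorem for codes** [MZ, Theorem 3.3], valid over any field. If $UV$ has full support and is not a direct sum of two nonzero codes with disjoint supports, then $\dim UV\ge k_U+k_V-1$.

The next lemma is a variant of Petridis's argument [Pe]; see [Le] for linear versions.

**Lemma 5.** *Let $U,V,W$ be codes and let $\lambda>0$. Suppose that*
$$\dim WU-\dim WU'\le\lambda(\dim U-\dim U')$$
*for all nonzero subcodes $U'\subseteq U$. Let $v_1,v_2,\dots$ be a basis of $V$. Put $V_j=\langle v_1,\dots,v_j\rangle$ and $\delta_j=\dim V_jU-\dim V_{j-1}U$. If $\delta_j=k_U$ for at most one $j$, then*
$$\dim VWU\le\dim WU+\lambda\sum_{j:\ \delta_j<k_U}\delta_j .$$

*Proof.* The subcode $U'=\{u\in U:v_ju\in V_{j-1}U\}$ has codimension $\delta_j$, and $v_jWU'\subseteq V_{j-1}WU$. So
$$\dim V_jWU-\dim V_{j-1}WU\le\dim WU-\dim WU'.$$
Sum over $j$. ∎

For codes $U,V$, let $\mathcal Z(U,V)\subseteq\mathbb P(U^*)\times\mathbb P(V^*)$ be the scheme defined by the kernel of $U\otimes V\to UV$. Each coordinate in the support of $UV$ is a point of this scheme.

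The following lemma is in the spirit of Petri's analysis of the quadrics through a curve.

**Lemma 6.** *Let $(A,B,C)$ be an $e$-trio with large dimensions. Let $\hat A\supseteq A$ be a code with $\dim\hat A\le k_A+O(e)$ and $\dim\hat AB\le k_A+k_B+O(e)$. Let $I$ be an information set of $\hat A$, and let $(a_i)_{i\in I}$ be the basis that restricts to the unit vectors on $I$. For $S\subseteq I$ put $\hat A_S=\langle a_i:i\in S\rangle$.*

*There is a set $J\subseteq I$ of size $O(e)$ such that $\hat A_J$ contains a nonzero word $a_*\in A$, every coordinate in $I\setminus J$ is $B$-simple, and the following hold.*

1. *$a_iB(-i)\subseteq\hat A_JB$ for all $i\in I$.*
2. *$\hat A(-Y)B=(\hat AB)(-Y)$ for $Y\subseteq I\setminus J$. Also $\dim\hat A_SB\le|S|+k_B+O(e)$ for $S\subseteq I$.*
3. *If $P\in I\setminus J$ and $J\subseteq S\subseteq I\setminus\{P\}$, then $\hat A_SB=\hat A_JB+\hat A_SB(-P)$.*
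4. *Put $\sigma(P)=\dim\bigl(\hat A_JB/\hat A_JB(-P)\bigr)$. Then $\sum_{P\in Y}\sigma(P)\le|Y|+O(e)$ for every $B$-independent set $Y$.*
5. *For $P\in I\setminus J$, the tangent space of $\mathcal Z(\hat A,B)$ at $P$ has dimension at most $\sigma(P)$.*

Here and below, $UB(-P)$ means the product of $U$ with $B(-P)$.

*Proof.* Put $R=\sum_{i\in I}a_iB(-i)$. This code vanishes on $I$. For $i\in I$ in the support of $B$, choose $b_i\in B$ with $b_i(i)=1$. The word $a_ib_i$ restricts to a unit vector on $I$, so
$$\hat AB=R\oplus\bigoplus_i Fa_ib_i .$$
Hence $\dim R\le k_B+O(e)$.

Start with any $\dim\hat A-k_A+1$ indices. The corresponding $a_i$ span a space containing a nonzero $a_*\in A$. Since $\dim a_*B=k_B$, the corresponding spaces $a_iB(-i)$ span at least $k_B-O(e)$ dimensions of $R$. Add $O(e)$ indices so that they span all of $R$. Then add the coordinates of $I$ that are not $B$-simple. This defines $J$ and gives (1). Item (2) follows from the displayed decomposition.

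For (3), let $i\in S$ and choose $b\in B(-i)$ with $b(P)=1$. Then $a_iB=Fa_ib+a_iB(-P)$, and $a_ib\in\hat A_JB$.

For (4), consider the map $\hat A_JB\to\bigoplus_{P\in Y}\hat A_JB/\hat A_JB(-P)$. It is onto, as one sees by using words of $B$ that restrict to unit vectors on $Y$. Its source has dimension at most $k_B+O(e)$. Its kernel contains $a_*B(-Y)$, which has dimension $k_B-|Y|$.

For (5), fix $x\in\hat A$ and $y\in B$ with $x(P)=y(P)=1$, and work in the chart $x=y=1$. A tangent vector is determined by the derivative it induces on $\hat AB$. This functional kills $xy$ and $\hat A(-P)B(-P)$. By items (2) and (3), the quotient $(\hat AB)(-P)/\hat A(-P)B(-P)$ has dimension at most $\sigma(P)$. ∎

## 3. Constructing the curve

A *realization* of $(A,B)$ consists of a function field $K/F$ of one variable and injective linear maps $\alpha:A\to K$ and $\beta:B\to K$ such that
$$\textstyle\sum_j u_jb_j=0\quad\Longrightarrow\quad\sum_j\alpha(u_j)\beta(b_j)=0\qquad(u_j\in A,\ b_j\in B).$$

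**Proposition 7.** *Let $(A,B,C)$ be an $e$-trio in which $m=k_B$ is large and $k_A,k_C\ge1000m$. Then $(A,B)$ has a realization.*

### Step 1: enlarging $A$

Choose a subcode $C_0\subseteq C$ that minimizes $\dim BC_0-1.01\dim C_0$. The value at $C$ is at most $m-1+e-0.01k_C<0$, so $C_0\ne0$. By (2), the value at $C_0$ is at least $m-1-0.01\dim C_0$. Hence $C_0$ has codimension at most $100e$ in $C$. Minimality also gives $\dim BC_0-\dim C_0\le m+e$.

Apply Lemma 5 with $U=C_0$ and $V=W=B$. Here $\delta_1=\dim C_0$, and the other $\delta_j$ sum to at most $m+e$. So
$$\dim B(BC_0)\le\dim BC_0+1.01(m+e).\tag{3}$$

Put $\hat A=(BC_0)^\perp\supseteq A$. By (2), $\dim\hat A\le k_A+101e$. Since $\hat AB\subseteq C_0^\perp$, Lemma 6 applies. Fix $I$, $J$, $(a_i)$ and $a_*$ as in that lemma.

### Step 2: a Riemann inequality

For a subcode $V\subseteq\hat A$, call a linear map $T:V\to\hat A$ a *shift* if
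$$\textstyle\sum_j v_jb_j=0\quad\Longrightarrow\quad\sum_jT(v_j)b_j=0\qquad(v_j\in V,\ b_j\in B).$$

**Claim.** *Let $Y\subseteq I\setminus J$ be $C_0$-independent of size $10m$. Let $J\subseteq S\subseteq I\setminus Y$ with $s=|S|\le11m$. Then there are a shift $T$ on $V=\hat A_S$ and a coordinate $P\in Y$ at which $T(\hat A_J)$ does not vanish.*

Put $W=(BC_0)(-Y)$. The set $Y$ lies in the support of $B$, so it is independent for $BC_0$ and for $B(BC_0)$. Hence $W^\perp=\hat A\oplus F^Y$, and (3) gives
$$\dim WB\le\dim W+1.01(m+e).$$

We first bound $\dim VW$. Choose a nonzero subcode $B_0\subseteq B$ that minimizes $\dim WB_0-1.1\dim B_0$. A nonzero $b\in B$ has at most $m+e$ zeros. By (1), the words of $A^\perp\supseteq W$ supported on these zeros span at most $e$ dimensions. So (2) gives $\dim WB_0\ge\dim W+\dim B_0-1-e$. Comparing with the value at $B$, we get
$$\dim B_0\ge0.9m-O(e)\ge0.8m.$$
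By (1), $B_0$ vanishes identically at no more than $0.2m+e$ coordinates.

We apply Lemma 5 with $U=B_0$ and the basis $(a_j)_{j\in S}$ of $V$. Evaluation at $j$ shows that $\delta_j\ge1$ whenever $j$ is in the support of $B_0$. Also $\sum\delta_j\le\dim VB\le s+m+O(e)$. If two of the $\delta_j$ were equal to $\dim B_0$, this sum would be at least $s+1.4m-O(e)$, which is impossible. Therefore
$$\dim VWB_0\le\dim W+1.01(m+e)+1.1\,(s+m+O(e)).$$
A general word of $B_0$ has at most $0.2m+e$ zeros, so $\dim VW\le\dim VWB_0+0.2m+e$. Since $s\le11m$, we obtain
$$\dim VW\le\dim W+s+4m.$$

The code $VW$ is supported on $\Omega_0=(\Omega\setminus I)\cup S$, and $|\Omega_0|=\dim W+10m+s$. So
$$H=\{h\in F^{\Omega_0}:h\perp VW\}$$
has dimension at least $6m$.

For $h\in H$ and $v\in V$ we have $hv\in W^\perp=\hat A\oplus F^Y$. Let $T_h(v)$ be the component of $hv$ in $\hat A$. If $\sum v_jb_j=0$, then $\sum T_h(v_j)b_j$ is a word of $C_0^\perp$ supported on $Y$. It is zero because $Y$ is $C_0$-independent. Thus $T_h$ is a shift.

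Suppose that $T_h(V)$ vanishes on $Y$ for every $h\in H$. Then $ha_j=T_h(a_j)\in\hat A$ for $j\in S$. Restricting to $I$ gives $ha_j=h(j)a_j$. We now show that $O(e)$ linear conditions force $h=0$.

- If $h$ vanishes on $J$, then $ha_*=0$.
- The word $a_*$ vanishes on $I\setminus J$, so it has only $O(e)$ zeros outside $I$. If $h$ vanishes at these too, then $h$ is supported on $S$.
- In that case $h(j)\neq0$ forces $a_j$ to have weight one. At most $101e$ of the $a_j$ have weight one, since otherwise $A$ would contain a nonzero word of weight $O(e)$.

So $\dim H=O(e)$, a contradiction.

Hence, for some $h\in H$ and $P\in Y$, the code $T_h(V)$ does not vanish at $P$. For $j\in S$, choose $b\in B(-j)$ with $b(P)=1$. Then $a_jb\in\hat A_JB$, so $T_h(a_j)b\in T_h(\hat A_J)B$. Therefore $T_h(\hat A_J)$ does not vanish at $P$ either. This proves the Claim.

### Step 3: good coordinates

Call $P\in I\setminus J$ *regular* if, for every $i\in I\setminus(J\cup\{P\})$, there is a shift $T_i$ on $\hat A_{J\cup\{i\}}$ such that $T_i(\hat A_J)$ does not vanish at $P$.

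Suppose that $33m$ coordinates of $I\setminus J$ are not regular, and choose a witness $i(P)$ for each. Consider the graph with edges $\{P,i(P)\}$. Each of its subgraphs has at most as many edges as vertices, so it is 3-colourable. Some colour class contains $11m$ of our coordinates. By (1), these include a $C_0$-independent set $Y$ of size $10m$. The set $S=J\cup i(Y)$ is disjoint from $Y$. The Claim now contradicts the choice of the witnesses.

So there are at least $m$ regular coordinates, and $m-e$ of them are $B$-independent. By Lemma 6(4), at least $m/3$ regular coordinates have $\sigma(P)\le1$. Call these *good*.

### Step 4: a formal branch through each good coordinate

Fix a good $P$. Choose $x\in\hat A$ and $y\in B$ with $x(P)=y(P)=1$. Since $\sigma(P)\le1$, there is $w\in\hat A_J$ with
$$\hat A_JB=Fwy+\hat A_JB(-P).$$

Let $R_\ell=F[z]/(z^\ell)$. We construct linear maps $\varphi:\hat AB\to R_\ell$ for $\ell=1,2,\dots$, each lifting the previous one. With $\alpha(a)=\varphi(ay)$ and $\beta(b)=\varphi(xb)$, they will satisfy
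$$\varphi(xy)=1,\qquad\varphi(ab)=\alpha(a)\beta(b),\qquad\alpha(w)=z.\tag{4}$$
For $\ell=1$ take evaluation at $P$.

Suppose $\varphi$ is given modulo $z^\ell$. Let $J\subseteq S\subseteq I\setminus\{P\}$. Call a linear map $\theta:\hat A_S\to R_\ell$ *compatible* if $\sum v_jb_j=0$ implies $\sum\theta(v_j)\beta(b_j)=0$.

By Lemma 6(3), every $v\in\hat A_S$ satisfies a relation $vy=\lambda wy+\sum v_jb_j$ with $\lambda\in F$, $v_j\in\hat A_S$ and $b_j\in B(-P)$. Here $\beta(y)=1$ and $\beta(b_j)\in(z)$. Nakayama's lemma gives:

$(*)$ *The values of a compatible map $\theta$ generate the ideal $(\theta(w))$. In particular, $\theta$ is determined by $\theta(w)$.*

Each map $\alpha\circ T_i$ is compatible on $\hat A_{J\cup\{i\}}$, and one of its values is a unit. By $(*)$, we can multiply it by a unit so that its value at $w$ is $1$. By $(*)$ again, these normalized maps agree on $\hat A_J$. So they define a single linear map $\theta:\hat A(-P)\to R_\ell$ with $\theta(w)=1$.

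This map is compatible. Indeed, suppose $\sum_{i\ne P}a_ib_i=0$. Evaluation at $i$ gives $b_i(i)=0$, so $a_ib_i\in\hat A_JB$. The relation is therefore a sum of relations, each involving only one of the spaces $\hat A_{J\cup\{i\}}$.

Consequently $\psi(ab)=\theta(a)\beta(b)$ defines a linear map on $\hat A(-P)B=(\hat AB)(-P)$. By $(*)$ we have $\alpha=z\theta$ on $\hat A(-P)$. Hence $\varphi=z\psi$ on $(\hat AB)(-P)$.

Multiplication by $z$ is a well-defined map $R_\ell\to R_{\ell+1}$. Define $\tilde\varphi:\hat AB\to R_{\ell+1}$ by
$$\tilde\varphi(xy)=1,\qquad\tilde\varphi=z\psi\ \text{ on }(\hat AB)(-P).$$
This lifts $\varphi$, so $\tilde\beta\equiv\beta \pmod{z^\ell}$. For $a\in\hat A(-P)$ we have $\tilde\alpha(a)=z\theta(a)$, and so
$$\tilde\varphi(ab)=z\theta(a)\beta(b)=\tilde\alpha(a)\tilde\beta(b).$$
For $a=x$ the same identity holds by definition. So (4) holds modulo $z^{\ell+1}$.

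In the limit we get maps $\varphi_P,\alpha_P,\beta_P$ with values in $F[[z]]$. They define a formal arc in $\mathcal Z(\hat A,B)$ centred at $P$. By Lemma 6(5), this scheme has dimension at most one at $P$. So the values of $\alpha_P$ and $\beta_P$ generate a field of transcendence degree at most one. This field contains $z$, so it is a function field of one variable.

### Step 5: injectivity

For a nonempty set $Z$ of good coordinates, let $\rho(Z)$ be the rank of $(\varphi_P)_{P\in Z}$ on $\hat AB$. Let $A^Z\subseteq A$ and $B^Z\subseteq B$ be the common kernels of the $\alpha_P$ and of the $\beta_P$.

Choose $a\in\hat A_J$ with $\alpha_P(a)\ne0$ for all $P\in Z$. The image of $aB$ has dimension $m-\dim B^Z$ and vanishes modulo $z$. The image of $\hat AB$ modulo $z$ is all of $F^Z$. Hence
$$\rho(Z)\ge m-\dim B^Z+|Z|.\tag{5}$$
On the other hand, the maps $\varphi_P$ kill $AB^Z$ and $A^ZB$. So (2) gives
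$$\rho(Z)\le m-\dim B^Z+O(e)\quad\text{if }B^Z\ne0,\tag{6}$$
$$\rho(Z)\le k_A-\dim A^Z+O(e)\quad\text{if }A^Z\ne0.\tag{7}$$

By (5) and (6), some $Z$ of size $O(e)$ has $B^Z=0$. Take such a $Z$ that is minimal under inclusion.

Suppose $|Z|\ge2$. Remove any one element to get $Z'=\{P_1,\dots,P_t\}$. Let $B_j$ be the common kernel of $\beta_{P_1},\dots,\beta_{P_j}$ in $B$, for $0\le j\le t$. By minimality, this chain is strictly decreasing and ends in a nonzero space. The first $j-1$ maps $\varphi_{P_i}$ kill $\hat AB_{j-1}$. Applying (2) in $F((z))$ to the image of $\hat AB_{j-1}$ under $\varphi_{P_j}$ gives
$$\rho(Z')\ge\sum_{j=1}^t\bigl(\dim\alpha_{P_j}(\hat A)+\dim(B_{j-1}/B_j)-1\bigr).$$
With (6), this yields $\sum_{P\in Z'}\dim\alpha_P(\hat A)=O(e)$. Two such sets $Z'$ cover $Z$, so $A^Z$ has codimension $O(e)$ in $A$. Then (7) gives $\rho(Z)=O(e)$, whereas (5) gives $\rho(Z)\ge m$. This is a contradiction.

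So $Z=\{P\}$, and $\beta_P$ is injective. Applying (2) in $F((z))$ to $\alpha_P(\hat A)\beta_P(B)$ gives $\rho(Z)\ge k_A-\dim A^Z+m-1$. By (7), $A^Z=0$. Thus $(\alpha_P|_A,\beta_P)$ is a realization. ∎

## 4. From a realization to algebraic geometric codes

The next lemma is Castelnuovo's hyperplane section argument, in a form valid in every characteristic.

**Lemma 8.** *Let $U\subseteq H^0(L)$ and $V\subseteq H^0(M)$ be base point free linear systems on a smooth projective curve $X$, with $U$ birational. Let $\gamma\geq0$. Suppose that*
$$\dim UV\le k_U+k_V-1+\gamma\qquad\text{and}\qquad\min(k_U-1,k_V)\ge\gamma+2 .$$
*Then $\deg L\le k_U-1+\gamma$.*

*Proof.* Let $u$ be the generic member of $U$, over an algebraic closure of the function field of $\mathbb P(U)$. Since $U$ is birational, the divisor $\Gamma$ of $u$ consists of $\deg L$ distinct points. As $uV$ vanishes on $\Gamma$,
$$\dim(UV)|_\Gamma\le k_U-1+\gamma.$$
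We have $\dim U|_\Gamma=k_U-1$. Since $\Gamma$ contains $k_U-1$ independent generic points of $X$, we also have $\dim V|_\Gamma\ge\min(k_U-1,k_V)\ge\gamma+2$. By Kneser's theorem, the code $(UV)|_\Gamma$ is decomposable.

The triples $(p,p',[u])$, where $p,p'$ have distinct images and $u(p)=u(p')=0$, form a projective bundle over an irreducible variety. So the Galois group acts 2-transitively on $\Gamma$. It preserves the partition of $\Gamma$ into the supports of the indecomposable summands of $(UV)|_\Gamma$. This partition therefore consists of singletons, and $\deg L=\dim(UV)|_\Gamma$. ∎

**Proposition 9.** *Let $(A,B,C)$ be an $e$-trio with large dimensions, and suppose that $(A,B)$ has a realization. Then there are $X,D,\Delta,L,M,N$ with $g\le\gamma$, with $\Delta$ disjoint from $D$, with $|\Omega\setminus D|+\deg\Delta=O(e)$, and with $L\otimes M\otimes N=\omega_X(D+\Delta)$, such that:*

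- *the realization embeds $A$ and $B$ as base point free birational systems in $H^0(L)$ and $H^0(M)$;*
- *$C$ embeds in $H^0(N)$ and generates $N$ along $\Delta$;*
- *the coordinates in $D$ of all three codes are given by evaluation.*

*Moreover, $(A,C)$ has a realization.*

*Proof.* **The curve.** Rescale so that $\alpha(A)$ and $\beta(B)$ contain $1$. Let $K_A$ be the field generated by $\alpha(A)$. Suppose that $\beta(B)$ spans a $K_A$-space of dimension $j$. Filter this space using a basis chosen from $\beta(B)$, and apply (2) to each graded piece. This gives $\dim AB\ge k_B+j(k_A-1)$, so $j=1$. By symmetry, $\alpha(A)$ and $\beta(B)$ generate the same field.

Let $X$ be the smooth projective curve of this field. Let $L$ and $M$ be the line bundles generated by $A$ and $B$. Lemma 8 gives
$$\deg L\le k_A-1+\gamma,\qquad\deg M\le k_B-1+\gamma.$$
Since $\deg L<2k_A-2$, Clifford's theorem shows that $L$ is nonspecial. So $k_A\le\deg L+1-g$, and $g\le\gamma$.

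**The points.** Say that a coordinate $P$ *lies on $X$* if there is $p\in X$ such that $\mathrm{ev}_P$ is a nonzero multiple of $\mathrm{ev}_p$ on $A$, and also on $B$. We claim that all but $O(e)$ coordinates lie on $X$.

Suppose not. By (1), we can choose many of the other coordinates to be independent for both $A$ and $B$. Extend them to an information set of $A$ and apply Lemma 6 with $\hat A=A$. This gives a set $Y$ of $e+1$ coordinates, none lying on $X$, that is independent for $A$ and $B$ and satisfies $A(-Y)B=(AB)(-Y)$.

Suppose $p\in X$ is a base point of $A(-Y)$. Then evaluation at $p$ kills $(AB)(-Y)$. So there are scalars $\lambda_P$ with
$$a(p)b(p)=\sum_{P\in Y}\lambda_P\,a(P)b(P)\qquad(a\in A,\ b\in B).$$
The left side is a bilinear form of rank one, so exactly one $\lambda_P$ is nonzero. That $P$ lies on $X$, a contradiction.

Thus $A(-Y)$ is base point free. It is birational, because $\dim A(-Y)-1>\frac12\deg L$. Since $\dim A(-Y)B=\dim AB-|Y|$, Lemma 8 gives
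$$\deg L\le k_A-(e+1)-1+\gamma<k_A-1.$$
This is impossible, and the claim follows.

Let $D$ be the set of $A$-simple coordinates that lie on $X$. They give distinct points of $X$. Trivialize $L$ and $M$ at these points so that the coordinates are evaluations.

**The third code.** We use the error-locator argument from the decoding of algebraic geometric codes. This part is symmetric in $A$ and $B$, so assume $\deg L\le\deg M$.

For $c\in C$, define $\ell_c(u)=\sum_{P\in D}c(P)u(P)$ on $H^0(L\otimes M)$. By the trio identity, the form $\ell_c(ab)$ on $A\times B$ has rank at most $|\Omega\setminus D|$. So it has rank $O(e)$ on $H^0(L)\times H^0(M)$.

Take the sections in its left kernel that vanish on a fixed effective divisor of degree $2g$. They form a subspace of codimension $O(e)$ in $H^0(L)$. Hence they generate a subsheaf $L(-\Delta_c)$ with $2g\le\deg\Delta_c=O(e)$.

We have $H^1(M\otimes L^{-1}(\Delta_c))=0$. By the base point free pencil trick, the products of these sections with $H^0(M)$ span $H^0(L\otimes M(-\Delta_c))$. So $\ell_c$ kills this space. By Serre duality there is a rational section $\omega_c$ of $\omega_X\otimes L^{-1}\otimes M^{-1}$ with polar divisor at most $(D\setminus\Delta_c)+\Delta_c$ and with residue $c(P)$ at each $P\in D\setminus\Delta_c$.

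For $\lambda\in F$, the section $\omega_{c+\lambda c'}-\omega_c-\lambda\omega_{c'}$ has a polar divisor of degree $O(e)$. The bundle has degree at most $2g-k_A-k_B$, so this section is zero. Thus $c\mapsto\omega_c$ is linear.

At a given $P\in D$, it is a linear condition on $c$ that $\omega_c$ have at most a simple pole with residue $c(P)$. A general $c$ violates this condition at every $P$ where some $c$ does. So after removing $O(e)$ points from $D$, it holds for all $c\in C$ and all $P\in D$.

Let $\Delta$ be the polar divisor of a general $\omega_c$ outside this new $D$. Then $\deg\Delta=O(e)$. Put $N=\omega_X\otimes L^{-1}\otimes M^{-1}(D+\Delta)$, trivialized on $D$ by residues. The map $C\to H^0(N)$ is injective because $|D|>k_C+e$. Its image generates $N$ along $\Delta$.

Finally, $\deg(L\otimes N)=|D|-\deg M+O(e)<|D|$. So a section of $L\otimes N$ that vanishes on $D$ is zero. Hence every relation between $A$ and $C$ holds on $X$, and $(A,C)$ has a realization. ∎

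## 5. Proof of Theorem 1

Let $m$ be a fixed multiple of $e$ that is large enough for Propositions 7 and 9. Take $\kappa$ with $\kappa e\ge1000m$.

Choose a $C$-independent set $S$ of size $k_C-m$. The restrictions of $A$, $C(-S)$ and $B$ to $\Omega\setminus S$ form an $e$-trio of dimensions $k_A,m,k_B$. Proposition 7 realizes its first two codes. Proposition 9 then realizes its first and third codes. Relations on $\Omega$ restrict to relations on $\Omega\setminus S$, so $(A,B)$ has a realization. Now apply Proposition 9 to $(A,B,C)$.

**Proof of (a).** Put $E=\Omega\setminus D$ and $\delta=\gamma-g$. The bundles $L,M,N$ have large degree. So they are nonspecial, and any effective divisor of degree $O(e)$ imposes independent conditions on their sections. Let $c_A,c_B,c_C$ be the codimensions of $A,B,C$ in these spaces of sections. Riemann–Roch gives
$$\delta=|E|-\deg\Delta+c_A+c_B+c_C.\tag{8}$$

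The trio identity and the residue theorem give
$$\sum_{P\in E}a(P)b(P)c(P)=\sum_{p\in\Delta}\operatorname{res}_p(abc).$$
Fix $a\ne0$ and regard both sides as bilinear forms in $(b,c)$. On $H^0(M)\times H^0(N)$, the right side has rank $\deg\Delta-\deg\gcd(\Delta,\operatorname{div}a)$. Restricting to $B\times C$ lowers the rank by at most $c_B+c_C$. The left side has rank at most the weight of $a$ on $E$. With (8), we get
$$\deg\gcd(\Delta,\operatorname{div}a)\ \ge\ \#\{P\in E:a(P)=0\}-\delta+c_A.\tag{9}$$
For general $a$ the left side is zero, so $c_A\le\delta$. The same argument applies to $B$ and $C$.

**Proof of (b).** For $S\subseteq E$, let $\Delta_S\le\Delta$ be the largest divisor on which all of $A(-S)$ vanishes. Apply (9) to a general $a\in A(-S)$, and use $A(-S)\subseteq H^0(L(-\Delta_S))$. This gives
$$|S|-\delta+c_A\le\deg\Delta_S\le r_A(S)+c_A.\tag{10}$$
In particular, $E$ has an $A$-independent subset $E_0$ with $|E_0|\ge|E|-\delta$.

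For $S,S'\subseteq E_0$ we have $A(-S)+A(-S')=A(-(S\cap S'))$. So for each pair $(p,j)$ with $j\ge1$ and $jp\le\Delta_{E_0}$, there is a smallest set $S\subseteq E_0$ with $jp\le\Delta_S$. This set is nonempty, since $A$ is base point free. Let $t$ be the number of such pairs, so $t\le|E_0|+c_A$. Let $t_1$ be the number of pairs whose smallest set is a singleton.

Average (10) over all subsets $S\subseteq E_0$. We get
$$\tfrac12t_1+\tfrac14(t-t_1)\ge\tfrac12|E_0|-\delta+c_A,$$
and hence $t_1\ge|E_0|-4\delta+3c_A$.

Put $E_1=\{P\in E_0:\Delta_{\{P\}}\ne0\}$. Then $t_1\le\deg\Delta_{E_1}\le|E_1|+c_A$. Therefore $|E_1|\ge|E|-5\delta$.

For each $P\in E_1$, the point $[\mathrm{ev}_P]\in\mathbb P(A^*)$ is the image of a point of $\Delta$. These points of $\Delta$ are distinct because $E_1$ is independent. Together with $D$, we have matched at least $n-5\delta$ coordinates with distinct points of $X$.

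At most $2c_A\le 2\delta$ points of $X$ share their image with another point. Otherwise some set $Z$ of at most $2c_A+2$ points would impose fewer than $|Z|-c_A$ conditions on $A$, while imposing $|Z|$ conditions on $H^0(L)$. Discarding these points proves (b).

**Proof of (c).** The image $X'$ of $X$ in $\mathbb P(A^*)\times\mathbb P(B^*)$ lies in $\mathcal Z(A,B)$. So does its translate $X''$ under a symmetry. Both curves contain all but $O(e)$ of the coordinates.

Suppose $X'\ne X''$. Then the tangent space of $\mathcal Z(A,B)$ has dimension at least two at each common point. Apply Lemma 6 with $\hat A=A$, and choose a large $B$-independent set $Y\subseteq I\setminus J$ of common points. Items (4) and (5) give $2|Y|\le|Y|+O(e)$, a contradiction. ∎

**Corollary 10.** *In Theorem 1, let $F=\overline{\mathbb F}_q$. Suppose that $(A,B)$ has a symmetry given by $x\mapsto x^q$ and a permutation with $n_1$ fixed points. Then, for some $g$ with $0\le g\le\gamma$,*
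$$n_1\le N_q(g)+7(\gamma-g).$$
*If $\mathbf A_q\ge7$, it follows that $n_1\le(\mathbf A_q+\varepsilon)\gamma+O_{q,\varepsilon}(1)$ for every $\varepsilon>0$.*

*Proof.* The symmetry defines an $\mathbb F_q$-structure on $\mathbb P(A^*)$, in which the fixed coordinates are rational. By (c), the image of $X$ is defined over $\mathbb F_q$. So is its normalization $X$. If a rational point has a unique preimage in $X$, that preimage is rational. Now apply (b). The last assertion follows from $N_q(g)\le(\mathbf A_q+\varepsilon)g+O_{q,\varepsilon}(1)$. ∎

## 6. Applications

Choose $q_0$ so that $\mathbf A_q\ge18\kappa+1$ for all $q\ge q_0$. Recall that extension of scalars preserves the dimension and the minimum distance of a code.

We use the AB bound in the following form. If a word of one code in a trio has support $S$, then the ranks of the other two codes on $S$ sum to at most $|S|$. This holds because their restrictions to $S$ are orthogonal for a nondegenerate form.

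### Proof of Theorem 2

Let $\mu=\mu_q(k)=2k-1+\gamma$. An optimal algorithm gives $\mathbb F_q$-linear forms $f_i,g_i,h_i$ on $\mathbb F_{q^k}$ with
$$\sum_{i=1}^{\mu}f_i(x)g_i(y)h_i(z)=\operatorname{Tr}(xyz)=\sum_{j\in\mathbb Z/k}(xyz)^{q^j}.$$
Put $\Omega_1=\{1,\dots,\mu\}$ and $\Omega=\Omega_1\sqcup\mathbb Z/k$. Let $A,B,C$ be spanned over $\overline{\mathbb F}_q$ by the words
$$\bigl(f_i(x);\,x^{q^j}\bigr),\qquad\bigl(g_i(y);\,y^{q^j}\bigr),\qquad\bigl(h_i(z);\,-z^{q^j}\bigr).$$
This is a trio of genus $\gamma$, and all three dimensions equal $k$. Frobenius, combined with the cyclic shift of $\mathbb Z/k$, is a symmetry that fixes the coordinates in $\Omega_1$.

For $x\ne0$, the form $\operatorname{Tr}(xyz)$ in $(y,z)$ has rank $k$. So at least $k$ of the values $f_i(x)$ are nonzero. Hence $A|_{\Omega_1}$ has dimension $k$ and distance at least $k$. Thus $\gamma\ge0$, and $A|_{\Omega_1}$ has defect at most $\gamma$. The same holds for $B$ and $C$.

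The support $S$ of a nonzero word of $A$ therefore contains at least $k$ points of $\Omega_1$. By (1), both $r_B(S)$ and $r_C(S)$ are at least $k-\gamma$. The AB bound gives $|S|\ge2k-2\gamma$. So $A$ has defect at most $3\gamma$, and likewise $B$ and $C$. We have a $(3\gamma+1)$-trio.

If $k\ge\kappa(3\gamma+1)$, then Corollary 10 gives
$$2k-1+\gamma\le(\mathbf A_q+\varepsilon)\gamma+O_{q,\varepsilon}(1).$$
Otherwise $\gamma>k/(3\kappa)-1$, and $1/(3\kappa)\ge2/(\mathbf A_q-1)$. Together the two cases give
$$\liminf_{k\to\infty}\frac{\gamma}{k}\ge\frac{2}{\mathbf A_q-1}.$$
The matching upper bounds are [Ra, Theorems 6.3 and 6.4], stated in §1. ∎

### Proof of Theorem 3

The upper bound is the construction of [CC]. On a curve of genus $g$ with $n+1$ rational points, a divisor of degree $2g+t$ gives a $t$-strongly multiplicative scheme whenever $3t+4g<n$.

For the lower bound, let $\mathcal C$ be $t$-strongly multiplicative, and put $h=n-3t$. Then $A=B=\mathcal C$ and $C=(\mathcal C\mathcal C)^\perp$ form a trio over $\mathbb F_q$, and all three codes are $t$-private. As in [DP], privacy controls only coset distances. We must extract true minimum distances from it.

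**A dimension bound.** Consider any trio on a set $\Omega'\ni0$ whose codes are $t_1$-, $t_2$- and $t_3$-private. We claim that
$$\text{the three dimensions sum to at most }\ 2|\Omega'|-(t_1+t_2+t_3)-1.\tag{11}$$
Decompose the product of the first two codes into indecomposable summands. Let $\Omega_0$ be the support of the summand that involves coordinate $0$. The restrictions of the three codes to $\Omega_0$ form a trio, and so do their restrictions to $\Omega'\setminus\Omega_0$.

On $\Omega_0$, Kneser's theorem bounds the sum of the dimensions by $|\Omega_0|+1$. On the complement the sum is at most $2|\Omega'\setminus\Omega_0|$, by the AB bound for a general word over $\overline{\mathbb F}_q$. Finally $|\Omega_0|\ge t_1+t_2+t_3+2$. Otherwise privacy would give three words whose product on $\Omega_0$ is nonzero exactly at $0$. This proves (11), and it also shows that $h\ge1$.

**Ranks.** Let $U$ be one of $A,B,C$, and let $S\subseteq\{1,\dots,n\}$ omit at most $2t$ players. Some product of words from the other two codes equals $1$ at $0$ and vanishes at the omitted players. Hence, on $U$, coordinate $0$ is in the span of the coordinates in $S$. It is not in the span of any $t$ of them. So
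$$r_U(S)\ge t+1\quad\text{whenever }|S|\ge n-2t.\tag{12}$$

Now let $S\subseteq\{1,\dots,n\}$ with $|S|\le t$. The code $U(-S)$ is $(t-|S|)$-private. Apply (11) to it and to the other two codes, all restricted to the complement of $S$. With (12) we get
$$k_U-r_U(S)\le t-|S|+2h.$$
Therefore $t+1\le k_U\le t+2h$, and $r_U(S)\ge\min(|S|,t)-2h$ for every set $S$ of players.

**Removing light words.** Assume $t\ge6\kappa h$. By the AB bound, a nonzero word of $U$ of weight $s$ satisfies $2\min(s-1,t)-4h\le s$. So $s\le6h$ or $s\ge2t-4h$.

Because of this gap, the words of weight at most $6h$ form a subspace. The average weight in a subspace is at least half the size of its support, so this support has size at most $12h$. By (12), a complement $U'$ of this subspace in $U$ has dimension at least $t+1$. It has distance at least $2t-4h$, and hence defect at most $6h$.

The three complements form a trio on $n+1$ coordinates, defined over $\mathbb F_q$, with $-5h\le\gamma<h$. This is a $6h$-trio. Corollary 10 gives
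$$n\le(\mathbf A_q+\varepsilon)h+O_{q,\varepsilon}(1).$$

If instead $t<6\kappa h$, then $h/n\ge1/(18\kappa+1)\ge1/\mathbf A_q$. In both cases $\liminf h/n\ge1/\mathbf A_q$. ∎

### Proof of Theorem 4

By spreading out, it suffices to treat the generic hyperplane section. Let $F_0$ be the function field of the dual projective space and let $F$ be its algebraic closure. Choose an affine chart over $F_0$ that contains $\Gamma$.

Let $A=B\subseteq F^\Gamma$ be the code of linear forms, and let $C=(AA)^\perp$. By the uniform position principle [EH], the codes $A$ and $AA$ are MDS. Hence so is $C$. The trio has dimensions $r+1$, $r+1$ and $d-2r-1-\alpha$, and its genus is $\alpha$.

Apply Theorem 1 with $e=\alpha+1$. It gives an integral curve in $\mathbb P^r$ that meets $\Gamma$ and has degree $\deg L=h^0(L)+g-1\le r+\alpha$. The group $\operatorname{Gal}(F/F_0)$ acts by symmetries of $(A,B)$, and it acts transitively on $\Gamma$. By (c), the curve contains all of $\Gamma$. ∎
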